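\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.08in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Claim}[theorem]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\vell}{v_{\mathrm{ell}}}
\newcommand{\vpar}{v_{\mathrm{par}}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

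\title[Classification of $\Z/2$-harmonic forms]{$\Z/2$-harmonic $1$-forms asymptotic to a linear form at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $v$ be a $\Z/2$-harmonic $1$-form on $\R^n$ which is asymptotic, at some polynomial rate, to a linear form of rank at least $3$. We show that $v$ is affine, or is a cylinder over an explicit form branched along an ellipsoid or an elliptic paraboloid. The singular set is not assumed to be smooth or bounded. We also show that for $n\geq3$ the examples of Donaldson and Yan are the only $\Z/2$-harmonic spinors on $\R^n$ with linear growth and nonempty compact singular set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{$\Z/2$-harmonic $1$-form} on $\R^n$ is a continuous map $v:\R^n\to\R^n/\{\pm1\}$ which, near each point where it is nonzero, equals $\pm\nabla u$ for a harmonic function $u$. Its \emph{singular set} consists of the zeros near which there is no such $u$. These objects and their spinor analogues describe the loss of compactness in gauge theory \cite{Taubes13,Taubes14} and the branched deformations of special Lagrangians \cite{He23}. Their singular sets are rectifiable \cite{Zhang22}, but need not be submanifolds \cite{TaubesWu20}.

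The simplest examples are the affine forms $\pm(Ax+c)$, with $A$ symmetric and trace-free. Suppose that
\begin{equation}\label{eq:signature}
 A=\diag(a_1,\dots,a_r),\qquad a_1,\dots,a_{r-1}>0,\qquad a_r=-(a_1+\dots+a_{r-1}),\qquad r\geq3 .
\end{equation}
Donaldson \cite{Donaldson25} for $r=3$, and Yan \cite{Yan25} for all $r$, found a non-affine form $\vell$ on $\R^r$ asymptotic to $\pm Ax$. It is a limit of Lawlor necks, and it models a component of the singular set shrinking to a point. There is a companion $\vpar$ on $\R^{r+1}$ with the same asymptote (both are defined in Section \ref{sec:model}). For certain $h_i>0$ determined by $A$, their singular sets are the quadrics
\begin{equation}\label{eq:quadrics}
 \Big\{x_r=0,\ \sum_{i<r}\frac{x_i^2}{h_i}=1\Big\}
 \qquad\text{and}\qquad
 \Big\{x_r=0,\ \sum_{i<r}\frac{x_i^2}{h_i}=2x_{r+1}\Big\}.
\end{equation}
We claim no novelty for these models. Examples branched along quadrics are studied by Zhou \cite{Zhou26}, and their special Lagrangian counterparts are due to Joyce \cite{Joyce01}.

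The problem is to decide which other forms are asymptotic to a linear one. When a smooth compact branching set is prescribed, results of Sun and of Haydys, Mazzeo and Takahashi show that a $\Z/2$-harmonic function is determined by its polynomial asymptote; see \cite[Section 1]{Yan25}. Zhou \cite{Zhou26} proved that the parameter map of Yan's family is injective. The closest work is that of Li, Mashayekhi and Zhang \cite{LMZ26}. They characterize the Donaldson--Yan examples in the setting of $\Z/2$-harmonic functions with quadratic growth which vanish to order $3/2$ along a smooth branching set of codimension two.

A form obtained as a blow-up limit is not known to have a smooth or bounded singular set, or a global potential. Our main result needs none of these.

\begin{theorem}\label{thm:main}
Let $A$ be a trace-free symmetric $n\times n$ matrix of rank $r\ge3$, and let $v$ be a $\Z/2$-harmonic $1$-form on $\R^n$ such that
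\begin{equation}\label{eq:blowdown}
 R^{-1}v(Rx)\to\pm Ax\quad\text{locally uniformly as }R\to+\infty .
\end{equation}
If $r<n$, suppose also that for some $\alpha\in[0,1)$,
\begin{equation}\label{eq:kernel}
 |\langle v(x),e\rangle|\le C(1+|x|)^\alpha\qquad\text{for all unit vectors }e\in\ker A .
\end{equation}
Then either $v=\pm(Ax+c)$ for some $c\in\R^n$, or one of $\pm A$ has exactly one negative eigenvalue and, after a rigid motion and a dilation, $v$ is the pull-back of $\vell$ or $\vpar$ by an orthogonal projection.
\end{theorem}

Here a dilation is $v\mapsto\lambda v(\cdot/\lambda)$ with $\lambda>0$. Both hypotheses hold if $v=\pm Ax+O(|x|^\alpha)$, and for invertible $A$ only \eqref{eq:blowdown} is required. The smoothness of the singular set is part of the conclusion. Two questions are left open: the case of rank $2$ with unbounded singular set, and whether \eqref{eq:kernel} follows from \eqref{eq:blowdown}.

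When the singular set is compact, we can drop all assumptions on the asymptote and allow any Dirac system. Let $\gamma_1,\dots,\gamma_n:\R^m\to\R^{m'}$ be linear maps with $\gamma_i^T\gamma_j+\gamma_j^T\gamma_i=2\delta_{ij}I_m$. A \emph{$\Z/2$-harmonic spinor} is a continuous map $f:\R^n\to\R^m/\{\pm1\}$ whose local branches on $\{f\ne0\}$ are smooth solutions of $\sum_i\gamma_i\partial_if=0$. Its singular set is defined as above. This includes closed and coclosed forms of every degree.

\begin{theorem}\label{thm:spinor}
Let $n\geq3$, and let $f$ be a $\Z/2$-harmonic spinor on $\R^n$ with $|f|\le C(1+|x|)$, whose singular set is compact and nonempty. Then, after a rigid motion and a dilation, $f=\iota\circ\vell$ for some $A$ as in \eqref{eq:signature} with $r=n$ and some linear isometric embedding $\iota:\R^n\to\R^m$.
\end{theorem}

\subsection{Sketch of the proof}
The method comes from the classification of Lawlor necks by X.~Li and Z.~Wang \cite{LW26}. They write the neck as a global gradient graph, and use a trace inequality to turn its potential into a subharmonic function on any competitor. We adapt both ingredients to the two-valued setting.

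The trace inequality (Lemma \ref{lem:trace}) now says that $\tr(M^{-1}B^2)\ge0$ whenever $M,B$ are symmetric and trace-free and $M$ has signature $(n-1,1)$. On the graph $\{(x,y):y=\pm\hat v(x)\}$ of either model $\hat v$, the vector $Ax-y$ is a global coordinate, and $x=\nabla U(Ax-y)$ for a function $U$ (Proposition \ref{prop:model}). The trace inequality then shows that
\begin{equation}\label{eq:Psi}
 \Psi(x):=U(Ax-v(x))+U(Ax+v(x))-\langle Ax,x\rangle
\end{equation}
is subharmonic for an arbitrary $v$. Since $\Psi$ is even in $v$, this holds across the singular set.

In Section \ref{sec:trace} we reduce to $n=r$ or $n=r+1$ and determine the signature of $A$. If $n=r$, a dilation matches the leading term of $v\mp Ax$ with that of $\vell$. Then $\Psi=O(|x|^{1-n})$, so $\Psi$ vanishes, and the equality case of the trace inequality gives $v=\vell$.

If $n=r+1$, the singular set may reach infinity, and we know nothing about its structure there. We show that far from $\ker A$ the form $v$ is described by the potential of a line charge on $\ker A$ with monotone density $\mu$. In this case $\Psi$ is a sum of squares. Subharmonicity carries bounds for $\Psi$ from the far region towards the line, where they become an approximate ordinary differential equation for $\mu$. Solving it improves the bound in the far region. After two rounds $\Psi$ decays, and so it vanishes.

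\section{Preliminaries}\label{sec:prelim}

We write $\cG(y,z):=\min\{|y-z|,|y+z|\}$, and $a\approx b$ if $a/b$ lies between two positive constants. Constants may depend on the form under consideration.

Call a continuous $f:\R^n\to\R^m/\{\pm1\}$ \emph{two-valued harmonic} if its local branches off $Z:=f^{-1}(0)$ are harmonic. We set $\nabla f:=0$ on $Z$. The forms and spinors above, and their components, are of this kind.

\begin{lemma}\label{lem:basic}
Let $f$ be two-valued harmonic.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item\label{it:cacc} $|f|$ is subharmonic, and $\fint_{B_\rho(x)}|\nabla f|^2\le C\rho^{-2}\sup_{B_{2\rho}(x)}|f|^2$.
\item\label{it:div} Let $X$ be a smooth vector field off $Z$ such that $|X|\le C|f|(1+|\nabla f|)$ and $|\Div X|\le C(1+|\nabla f|^2)$ locally. Extend $X$ and $\Div X$ by zero. Then $\Div X$ is the distributional divergence of $X$.
\item\label{it:line} $\cG(f(x+Le),f(x))\le\int_0^L|\partial_ef|(x+\tau e)\,d\tau$.
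\item\label{it:uc} Suppose $\hat f$ is two-valued harmonic and $\{\hat f\neq0\}$ is connected and dense. If $f=\hat f$ on a nonempty open set, then $f\equiv\hat f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $|f|$ is continuous, and subharmonic where positive. For $\delta>0$ we have $\Delta(|f|-\delta)_+^2\ge2(1-\delta/|f|)_+|\nabla f|^2$. Test against a cut-off and let $\delta\to0$.

(ii) Multiply $X$ by $\chi(|f|/\delta)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The extra term in the divergence is at most $C|\nabla f|(1+|\nabla f|)\mathbf 1_{\{\delta<|f|<2\delta\}}$. By (i), it tends to $0$ in $L^1_{\rm loc}$.

(iii) This is clear if the segment misses $Z$. Otherwise integrate from each endpoint to the nearest zero.

(iv) The set of points near which $f=\hat f$ is open. It is closed in $\{\hat f\ne0\}$, since at a limit point both maps are nonzero and have analytic branches.
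\end{proof}

In particular, if $f$ has linear growth and no zeros, then it is single-valued, and so affine.

Let $v,A$ be as in Theorem \ref{thm:main}. Choose coordinates $x=(x',t)\in\R^r\times\R^{n-r}$ in which $A=\diag(a_1,\dots,a_r,0,\dots,0)$, and write
\[
 \rho:=|x'|,\qquad v=(v',v_t),\qquad B:=\nabla v .
\]
The matrix $B$ is symmetric and trace-free; in particular $\partial_ev=\nabla\langle v,e\rangle$. On the open set where $\langle v,Ax\rangle\ne0$, let $v^+$ be the branch with $\langle v^+,Ax\rangle>0$. It is smooth, and $|v^+-Ax|=\cG(v,Ax)$.

\section{Trace inequality and the behavior at infinity}\label{sec:trace}

\subsection{The trace inequality}
The next lemma is the small-slope analogue of \cite[Lemma 3.1]{LW26}, which is in turn related to Yuan's convexity theorem \cite{Yuan06}. When $M$ has only two distinct eigenvalues, it is the inequality of Stein and Weiss \cite{SW60}.

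\begin{lemma}[Trace inequality]\label{lem:trace}
Let $n\ge3$, and let $M,B$ be trace-free symmetric $n\times n$ matrices. If $M$ has $n-1$ positive eigenvalues, then $\tr(M^{-1}B^2)\ge0$. Equality holds exactly when $B\in\R M$.
\end{lemma}

\begin{proof}
Write $M=\diag(m_1,\dots,m_n)$, where $m_i>0$ for $i<n$ and $-m_n=\sum_{i<n}m_i$. Then
\[
 \tr(M^{-1}B^2)=\bigg[\sum_{i<n}\frac{B_{ii}^2}{m_i}-\frac{(\sum_{i<n}B_{ii})^2}{\sum_{i<n}m_i}\bigg]+\sum_{i<j}\Big(\frac1{m_i}+\frac1{m_j}\Big)B_{ij}^2 .
\]
The coefficients in the last sum are positive because $n\geq3$. The bracket is nonnegative by Cauchy--Schwarz, and vanishes exactly when $B_{ii}/m_i$ is independent of $i$.
\end{proof}

Call a smooth function $U$ on an open subset of $\R^n$ \emph{admissible} if $\tr(\nabla^2U\,B^2)\ge0$ for every trace-free symmetric $B$. A smooth convex nondecreasing function of an admissible function is again admissible.

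\begin{corollary}\label{cor:sub}
Let $v$ be any $\Z/2$-harmonic $1$-form and $A$ any trace-free symmetric matrix. Let $U$ be admissible on an open set containing all the points $Ax\pm v(x)$. Then the function \eqref{eq:Psi} satisfies, as a distribution on $\R^n$,
\begin{equation}\label{eq:DeltaPsi}
 \Delta\Psi=\sum_\pm\tr\big(\nabla^2U(Ax\pm v)\,(A\pm B)^2\big)\ge0 .
\end{equation}
\end{corollary}

\begin{proof}
Off $Z$ this is the chain rule. Near a point of $Z$, the function $\Theta:=\sum_\pm U(Ax\pm v)-2U(Ax)$ is a smooth function of $(x,v)$ which is even in $v$ and vanishes at $v=0$. So Lemma \ref{lem:basic}\ref{it:div} applies to $\Theta e_i$ and to $\nabla\Theta$.
\end{proof}

\subsection{Splitting off the kernel}
From now on $v,A$ are as in Theorem \ref{thm:main}. We first use the trace inequality to confine the singular set. Write $\langle t\rangle:=(1+|t|^2)^{1/2}$.

\begin{lemma}\label{lem:branch}
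Let $\beta:=(1+\alpha)/2$. For some $C_0$, the branch $v^+$ is defined on $\{\rho\ge C_0\langle t\rangle^\beta\}$.
\end{lemma}

\begin{proof}
Let $x_0=(x_0',t_0)$ lie in this set, and put $\rho=|x_0'|$ and $x_1=(x_0',0)$. Fix $\delta\in(0,1)$. By Lemma \ref{lem:basic}\ref{it:line}, Minkowski's inequality, and Lemma \ref{lem:basic}\ref{it:cacc} for $v_t$,
\[
 \Big(\fint_{B_{\delta\rho}}\cG\big(v(x_0+z),v(x_1+z)\big)^2dz\Big)^{1/2}
 \le\frac{C|t_0|(\rho+|t_0|)^\alpha}{\delta\rho}\le\frac{C\rho}{\delta C_0}.
\]
By \eqref{eq:blowdown}, $\cG(v(x_1+z),Ax_0)\le C\delta\rho+o(\rho)$ for $|z|\le\delta\rho$. Taking $\delta$ small and then $C_0$ large, we can make $\rho^{-2}\fint_{B_{\delta\rho}(x_0)}\cG(v,Ax_0)^2$ as small as we wish.

Let $e=Ax_0/|Ax_0|$. The quadratic form $q(y)=|y|^2-\frac n{n-1}\langle y,e\rangle^2$ is admissible by Lemma \ref{lem:trace}. So $q(v)$ is subharmonic, by Corollary \ref{cor:sub} applied with the zero matrix. Since $q(Ax_0)\approx-\rho^2$, the mean of $q(v)$ over $B_{\delta\rho}(x_0)$ is negative. Hence $q(v(x_0))<0$, which gives $\langle v(x_0),e\rangle\ne0$.
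\end{proof}

For a large constant $\Lambda$, which we increase when needed, put
\[
 \eps(x):=|x|^{1/2}/\rho,\qquad \cO:=\{\rho^2>\Lambda|x|\}=\{\eps^2<1/\Lambda\}.
\]

\begin{proposition}\label{prop:split}
The form $v$ is the pull-back, by an orthogonal projection, of a form which satisfies the same hypotheses and, after a rigid motion, one of the following.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item\label{it:a} $n=r$, and $v^+=Ax-\kappa|x|^{-n}x+O(|x|^{-n})$ at infinity for some $\kappa\in\R$.
\item\label{it:b} $n=r+1$, and there is $b>0$ such that $|v_t|\le b$ on $\R^n$, $\fint_{B_R}|v_t|\to b$ as $R\to+\infty$, and $|v_t^++b|\le C\eps^{r-2}\le b/2$ on $\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth function of $\rho/(C_0\langle t\rangle^\beta)$ which is $0$ on $[0,2]$ and $1$ on $[3,\infty)$. For $e\in\ker A$ put $v_e=\langle v,e\rangle$ and $\phi=\Delta(\chi v_e^+)$. Suppose $|v_e|\le C(1+|x|)^{a}$, where $0\le a<1$. Increasing $a$ slightly, we may assume that $a':=a-(1-\beta)$ is nonzero. The function $\phi$ is supported where $\rho\approx\langle t\rangle^\beta$, and $|\phi|\le C\langle t\rangle^{a-2\beta}$ by the interior gradient estimate. Since $r\geq3$,
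\[
 \int_{B_R}|\phi|\le CR^{n-r+a+\beta(r-2)}\le CR^{n-2+a'} .
\]
Let $F$ be the Newtonian potential of $\phi$, where for $a'>0$ we subtract from the kernel its value at $x=0$. Then $\Delta F=\phi$, and summing over dyadic shells gives $\fint_{B_R}|F|\le CR^{a'}$. The harmonic function $\chi v_e^+-F$ grows sublinearly, so it is a constant $b_e$. The set $\{\chi\ne1\}$ occupies a fraction $O(R^{-(1-\beta)r})$ of $B_R$. Hence
\[
 \fint_{B_R}\big||v_e|-|b_e|\big|\le CR^{a'} .
\]
If $a'>0$, then subharmonicity gives $|v_e|\le C(1+|x|)^{a'}$, and we repeat the argument. After finitely many steps $a'<0$. Then $\fint_{B_R}|v_e|\to|b_e|$ and $|v_e|\le|b_e|$. The constant $b_e=\lim\fint_{B_R}\chi v_e^+$ is linear in $e$.

If $b_e=0$, then $v_e\equiv0$, so $\partial_ev=0$, and $v$ is invariant along $e$ by Lemma \ref{lem:basic}\ref{it:line}. Removing these directions leaves $n=r$ or $n=r+1$.

If $n=r$, then outside a ball $v^+-Ax$ is the gradient of a harmonic function and is $o(|x|)$. Expand it in spherical harmonics and remove the constant term by a translation. This gives \ref{it:a}.

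If $n=r+1$, reflect $t$ if necessary so that $b:=-b_{e_n}>0$. We may now run the argument with $\alpha=a=0$ and $\beta=1/2$. For $x\in\cO$ it gives
\[
 |v_t^++b|=|F|\le C\int_\R\frac{\langle\tau\rangle^{r/2-1}\,d\tau}{(\rho^2+(t-\tau)^2)^{(r-1)/2}}\le C|x|^{r/2-1}\rho^{2-r}. \qedhere
\]
\end{proof}

\subsection{The line charge}\label{sec:line}
Assume that we are in case \ref{it:b} and that $v$ is not affine. Let $\Gamma(x):=|x|^{2-n}=|x|^{1-r}$, and put
\[
 \sigma:=b-|v_t|\ \text{ on }\R^n,\qquad \eta:=(Ax-v^+)'\ \text{ on }\cO .
\]
The function $\sigma$ is nonnegative and superharmonic, and its means over $B_R$ tend to $0$. So $\sigma=\Gamma*\nu$ for a measure $\nu\geq0$. We have $\nu\neq0$, as otherwise $v$ has no zeros. Thus $\sigma>0$.

The measure $\nu$ is supported in $\{v_t=0\}$, and hence in a tube $\cT=\{|y'|^2\le C(1+|y_t|)\}$. Since $\sigma\le b$, every ball of radius $a$ has $\nu$-measure at most $Ca^{r-1}$. Define
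\[
 \mu(\tau):=\begin{cases}\mu_0+\nu(\{0\le y_t\le\tau\}),&\tau\ge0,\\ \mu_0-\nu(\{\tau<y_t<0\}),&\tau<0,\end{cases}
\]
where the constant $\mu_0$ is chosen in Lemma \ref{lem:line} below. The function $\mu$ is nondecreasing. Covering $\cT\cap\{|y_t|\le R\}$ by balls of radius $\sqrt R$ gives
\begin{equation}\label{eq:Lip}
 |\mu(\tau)-\mu(\tau')|\le CR^{r/2-1}\big(|\tau-\tau'|+\sqrt R\big)\qquad\text{for }|\tau|,|\tau'|\le R,\ R\geq1 .
\end{equation}

For large $R$ we measure the size of $\mu$ by the positive quantities
\[
 m(R):=\mu(R)-\mu(-R),\qquad I(R):=\int_R^\infty\frac{m(a)}{a^{r}}\,da,\qquad N:=R^{r-1}I,\qquad J:=R^{r/2-1}I .
\]
Then $I$ is decreasing, $N$ is nondecreasing, and $1+|\mu(\pm R)|\le Cm(R)\le CN(R)$. In particular $N(2R)\approx N(R)$. By \eqref{eq:Lip} and differentiation,
\begin{equation}\label{eq:J}
 J\le C,\qquad \frac{RJ'}{J}=\frac r2-1-\frac mN\ \ge\ \frac12-\frac mN\quad\text{a.e.}
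\end{equation}
Integration by parts gives $\int(R+|y|)^{1-r}d\nu(y)\approx I(R)$. Therefore
\begin{equation}\label{eq:sigma}
 \sigma\ge cI(R)\ \text{ on }B_R,\qquad \int_{B_R}|\nabla\sigma|\le CRN(R).
\end{equation}

Let $D=D(\tau):=|x-\tau e_n|$. The field of the line charge with density $\mu$ is
\begin{equation}\label{eq:V}
 V(x):=\int_\R\nabla\Gamma(x-\tau e_n)\mu(\tau)\,d\tau=(-\bar\eta,\bar\sigma),\qquad
 \bar\eta=(r-1)x'\!\int\frac{\mu\,d\tau}{D^{r+1}},\quad \bar\sigma=\int\frac{d\mu}{D^{r-1}} .
\end{equation}
We write $[\,\cdot\,]$ for the mean over the sphere on which $\rho$ and $t$ are constant.

\begin{lemma}\label{lem:line}
After a translation in $x'$, and for a suitable $\mu_0$, the following hold on $\cO$ with $N=N(|x|)$:
\begin{gather}
 \sigma=(1+O(\eps))\bar\sigma,\qquad \eta=\bar\eta+O(\eps N\rho^{1-r}),\qquad|\bar\eta|\le CN\rho^{1-r},\label{eq:first}\\
 [\sigma]=(1+O(\eps^2))\bar\sigma,\qquad[\langle\eta,x'\rangle]=\langle\bar\eta,x'\rangle+O(\eps^2N\rho^{2-r}).\label{eq:second}
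\end{gather}
Moreover $|\bar\eta|\le CN(R)\rho^{1-r}$ on all of $B_R$ for large $R$.
\end{lemma}

\begin{proof}
For $|x|\le R$, splitting the integral at $|\tau|=2R$ gives
\begin{equation}\label{eq:Dint}
 \int D^{-r}(1+|\mu|)\,d\tau\le CN(R)\rho^{1-r}.
\end{equation}
This proves the bounds on $\bar\eta$.

Let $x\in\cO$ and $y=(y',\tau)\in\cT$. Then $|y'|^2\le C(|x|+D)\le C\eps^2D^2$. For $j=0,1$, Taylor's formula gives
\begin{equation}\label{eq:Taylor}
 \nabla^j\Gamma(x-y)=\nabla^j\Gamma(x-\tau e_n)-\partial_{y'}\nabla^j\Gamma(x-\tau e_n)+O(\eps^2D^{1-r-j}),
\end{equation}
where $\partial_{y'}$ is the derivative in the direction $y'$. The middle term is $O(\eps D^{1-r-j})$. For $j=0$ it is odd in $x'$, and for $j=1$ its inner product with $x'$ is odd in $x'$. Integrating the case $j=0$ against $\nu$ proves the statements about $\sigma$.

For $y\in\cT$, let $\lambda_y$ be length measure on the ray $y+\R_+e_n$ if $y_t\ge0$, and minus length measure on $y-\R_+e_n$ if $y_t<0$. In both cases $\partial_t\Gamma*\lambda_y=\Gamma(\cdot-y)$. The measure $\lambda:=\int\lambda_y\,d\nu(y)$ is supported in $\cT$, has one sign on each side of $\{t=0\}$, and projects to $(\mu-\mu_0)\,d\tau$.

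On $\cO$ we have $v_t^+=\sigma-b$. So the form $v^+-Ax+be_n-\nabla\Gamma*\lambda$ is closed and coclosed, and has no $t$-component. Hence it is independent of $t$. Restricting to $t=0$, we see that it is the gradient of a harmonic function on an exterior domain of $\R^r$, and is $o(\rho)$. It therefore equals
\[
 c+c'\rho^{-r}x'+O(\rho^{-r}),
\]
where the radial component of the last term has mean zero on spheres. A translation in $x'$ makes $c=0$, and only changes the constants in the preceding estimates. Choose $\mu_0$ so that $\mu_0\int_\R\nabla\Gamma(x-\tau e_n)\,d\tau=c'\rho^{-r}x'$. The statements about $\eta$ now follow by integrating \eqref{eq:Taylor} with $j=1$ against $\lambda$ and using \eqref{eq:Dint}.
\end{proof}

\subsection{The signature constraint}
For a symmetric matrix $T$, define
\[
 Q(B):=(\tr TB)^2+\tfrac12|TB-BT|^2,\qquad S(y):=Ty\otimes Ty-\langle Ty,y\rangle T+\tfrac12|Ty|^2I_n .
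\]
If $y$ is a smooth closed $1$-form and $B=\nabla y$, then the first two terms of $S(y)$ together have double divergence $(\tr TB)^2-\tr(TBTB)$. Adding the third term,
\begin{equation}\label{eq:divdiv}
 \sum_{k,l}\partial_k\partial_lS_{kl}(y)=Q(\nabla y)+\langle T^2y,\nabla\Div y\rangle .
\end{equation}
By Lemma \ref{lem:basic}\ref{it:div}, this holds distributionally for $y=v$, without the last term.

Take $T=a_i^{-1}e_i\otimes e_i-a_j^{-1}e_j\otimes e_j$, where $i,j\le r$ are distinct. Then $T$ commutes with $A$ and $\tr TA=0$, so $Q$ vanishes to second order at $A$. Let $V\in L^1_{\rm loc}$ be a closed $1$-form such that $\omega:=-\Div V$ is a signed measure supported on $\ker A$. Subtract from \eqref{eq:divdiv} its value at $Ax$ and its linearization at $Ax$ in the direction $V$. For $\zeta\in C_c^\infty(\R^n)$ we obtain
\begin{equation}\label{eq:flux}
 0\le\int\zeta\,Q(B)=\Big(\frac1{a_i}+\frac1{a_j}\Big)\int\zeta\,d\omega+\int\langle\nabla^2\zeta,\cR\rangle\qquad\text{if }\zeta\ge0,
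\end{equation}
where $\cR:=S(v)-S(Ax)-DS(Ax)[V]$.

\begin{proposition}\label{prop:signature}
Suppose $v$ is not affine. Then, after replacing $A$ by $-A$ if necessary, $A$ has exactly one negative eigenvalue, and in case \ref{it:a} also $\kappa>0$.
\end{proposition}

\begin{proof}
In case \ref{it:a}, take $V=-\kappa|x|^{-n}x$ and $\zeta=\zeta_0(x/R)$, with $\zeta_0=1$ near $0$. Since $\cR=O(|x|^{1-n})$, letting $R\to+\infty$ gives
\[
 \int Q(B)=\kappa\,|\Sph^{n-1}|\,(a_i^{-1}+a_j^{-1}).
\]
If $\kappa=0$, then $B$ commutes with all the matrices $T$, so it is diagonal. Each $v_i^+$ is then locally a harmonic function of $x_i$ alone. So $v^+$ is affine, and so is $v$ by Lemma \ref{lem:basic}\ref{it:uc}. Thus $\kappa\ne0$, and changing the sign of $(A,\kappa)$ we may assume $\kappa>0$. Then $a_i^{-1}+a_j^{-1}\ge0$ for all $i\ne j$, so only one $a_i$ is negative.

In case \ref{it:b}, suppose that $A$ has two eigenvalues of each sign. Take $V$ from \eqref{eq:V}, so that $\omega$ is a positive multiple of $\mu\,dt$. We claim that
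\begin{equation}\label{eq:rem}
 \int_{B_R}|\cR|=o(R^3N(R)).
\end{equation}
Note that $S(y)$ depends only on $y'$. Fix $\delta>0$. Where $\rho\ge\delta R$, \eqref{eq:first} gives
\[
 |\cR|\le C(R|\eta-\bar\eta|+|\eta|^2)\le C_\delta R^{1/2}I(R),
\]
so this region contributes at most $C_\delta R^{5/2}N$. Where $\rho\le\delta R$, \eqref{eq:blowdown} gives $|v|\le C\delta R$ for large $R$. Also $|\partial_tv|=|\nabla\sigma|$ a.e. By Lemma \ref{lem:basic}\ref{it:line},
\[
 |\cR|\le C\delta R\big(|\bar\eta|+\cG(v',Ax)\big)
 \le C\delta R\Big(|\bar\eta|+\cG\big(v'(x',0),Ax\big)+\Big|\int_0^t|\nabla\sigma|(x',\tau)\,d\tau\Big|\Big).
\]
By Lemma \ref{lem:line} and \eqref{eq:sigma}, each of the three terms in the last bracket has integral at most $CR^2N$ over $B_R$. So this region contributes at most $C\delta R^3N$, which proves \eqref{eq:rem}.

Now use \eqref{eq:flux} with $\zeta=\zeta_0(x/R)$ and with both signs of $a_i^{-1}+a_j^{-1}$. We get $\int\zeta(0,t)\mu(t)\,dt=o(RN)$. Take $\zeta_0$ supported in $\{1<t<2\}$, and then in $\{-2<t<-1\}$. As $\mu$ is monotone, we find $m=o(N)$. By \eqref{eq:J}, $J$ is then both bounded and unbounded, a contradiction.
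\end{proof}

\section{The two models as global gradient graphs}\label{sec:model}

Fix $a_1,\dots,a_r$ as in \eqref{eq:signature}. For $h_1,\dots,h_{r-1}>0$ and $s\in\R$, let
\begin{gather*}
 \Pi(s):=\prod_{i<r}(h_i+s^2),\qquad w(s):=\int_0^s\frac{d\tau}{\sqrt{\Pi(\tau)}},\qquad w_\infty:=w(+\infty),\\
 d_i(s):=\int_0^s\frac{d\tau}{(h_i+\tau^2)\sqrt{\Pi(\tau)}}\quad(i<r),\qquad d_r(s):=-\sum_{i<r}d_i(s)-\frac1{s\sqrt{\Pi(s)}} .
\end{gather*}
There is a unique $h$ for which $d_i(+\infty)=a_i$ for all $i$; compare \cite{Yan25,Zhou26}. Indeed, these equations say that $h$ is a critical point of $2w_\infty+\sum_{i<r}a_ih_i$, which is positive, proper and strictly convex on $(0,\infty)^{r-1}$.

Put $\ell_i:=\sqrt{h_i+s^2}$ for $i<r$, $\ell_r:=s$, and $g_i:=a_i-d_i$. Then, for all $i\le r$,
\begin{equation}\label{eq:g}
 d_i'=\frac1{\ell_i^2\sqrt\Pi},\qquad\sum_{j\le r}g_j=\frac1{s\sqrt\Pi},\qquad g_i=\frac{s^{-r}}r\big(1+O(s^{-2})\big)\ \text{ as }s\to+\infty .
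\end{equation}
Let $\cL\subset\R^n\times\R^n$ be the set of points $(x,y)$ with
\[
 x_i=\ell_i(s)u_i,\qquad y_i=d_i(s)\ell_i(s)u_i\qquad(i\le r,\ s\in\R),
\]
in one of the following two cases. Note that $d_r\ell_r$ is smooth and negative on $\R$.
\begin{itemize}
\item \emph{Ellipsoid:} $n=r$ and $u\in\Sph^{r-1}$. Put $\cD:=\R^n\setminus\{0\}$.
\item \emph{Paraboloid:} $n=r+1$, $u\in\R^r$, $t=(|u|^2-s^2)/2$ and $y_t=-w(s)$. Extend $A$ by zero, and put $\cD:=\R^r\times(-w_\infty,w_\infty)$.
\end{itemize}

\begin{proposition}\label{prop:model}
The set $\cL$ is the graph of a $\Z/2$-harmonic $1$-form, called $\vell$ or $\vpar$ respectively. It satisfies the hypotheses of Theorem \ref{thm:main}, and vanishes exactly on the corresponding quadric in \eqref{eq:quadrics}. There is an admissible $U\in C^\infty(\cD)$ such that
\begin{equation}\label{eq:graph}
 \cL=\{(x,y):Ax-y\in\cD,\ x=\nabla U(Ax-y)\}.
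\end{equation}
Where $s\ne0$, the matrix $(\nabla^2U)^{-1}$ is trace-free with $n-1$ positive eigenvalues.
\end{proposition}

\begin{proof}
For $s\neq0$, the sum $\sum_{i\le r}x_i^2/\ell_i^2$ equals $1$, respectively $2t+s^2$. By monotonicity in $s^2$, this equation has at most one solution $s^2>0$. It has none exactly when $x_r=0$ and $x$ lies on or inside the quadric, and these points correspond to $s=0$. So $(s,u)\mapsto x$ is onto, and its fibers are the orbits of $(s,u_r)\mapsto(-s,-u_r)$. This involution sends $y$ to $-y$. As the map is proper, $\pm y$ is a continuous function of $x$. It vanishes exactly where $s=u_r=0$.

The point $x$ is a local coordinate on $\cL$ unless $s=u_r=0$. Let $\bn$ have components $x_i/\ell_i^2$, followed by $-1$ for the paraboloid. For $s\neq0$ we have $\nabla s=\bn/(s|\bn|^2)$, and so
\begin{equation}\label{eq:M}
 M:=\frac{\partial(Ax-y)}{\partial x}=\diag(g_1,\dots,g_r)-\frac1{s\sqrt\Pi}\,\frac{\bn\otimes\bn}{|\bn|^2},
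\end{equation}
where the diagonal matrix is extended by zero for the paraboloid. This is symmetric and trace-free by \eqref{eq:g}, so $\pm y$ is $\Z/2$-harmonic.

Let $\xi:=Ax-y$. Then $\xi_i=b_i(s)u_i$ with $b_i:=\ell_ig_i$, and for the paraboloid $\xi_t=w(s)$. We have $g_i>0$ if $i<r$ or $s>0$. So \eqref{eq:g} gives
\[
 \ell_ib_i'=sg_i-\Pi^{-1/2}<0\quad(i<r),\qquad b_r'=-\sum_{i<r}g_i<0 .
\]
Also $b_i\approx s^{1-r}$ as $s\to+\infty$, and $b_i\approx|s|$ as $s\to-\infty$. Hence $(s,u)\mapsto\xi$ is a diffeomorphism onto $\cD$. On $\{s\ge0\}$ we have $|\xi|\le C(1+|u|)\le C(1+|x|)^{1/2}$, which gives \eqref{eq:blowdown} and \eqref{eq:kernel}.

Define
\begin{equation}\label{eq:U}
 U(\xi):=\frac12\sum_{i\le r}x_i\xi_i-\varphi(s),\qquad
 \varphi:=\frac w2\ \text{ (ellipsoid)},\qquad\varphi:=\int_0^s\frac{\tau^2d\tau}{2\sqrt{\Pi}}\ \text{ (paraboloid)}.
\end{equation}
By \eqref{eq:g}, $dU=\langle x,d\xi\rangle$. This proves \eqref{eq:graph}, and shows that $\nabla^2U=M^{-1}$ for $s\ne0$.

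If $s>0$, then \eqref{eq:M} is a positive semidefinite matrix minus a matrix of rank one. If $s<0$, it is a matrix with at most one negative eigenvalue plus a positive semidefinite one. In both cases $M$ has at most one negative eigenvalue. Being invertible and trace-free, it has exactly $n-1$ positive ones. So $U$ is admissible, by Lemma \ref{lem:trace} and continuity.
\end{proof}

Since $\varphi$ is odd, \eqref{eq:U} shows that the function \eqref{eq:Psi} vanishes identically when $v$ is the model.

\section{Proof of Theorem \ref{thm:main}}\label{sec:comparison}

Suppose that $v$ is not affine. By Propositions \ref{prop:split} and \ref{prop:signature}, we may assume that the nonzero eigenvalues of $A$ are as in \eqref{eq:signature}, and that either \ref{it:a} holds with $\kappa>0$, or \ref{it:b} holds. Let $U$ be the potential of $\vell$ or $\vpar$ accordingly.

We shall prove that $\Psi\equiv0$, and then use the following consequence of \eqref{eq:DeltaPsi} and Lemma \ref{lem:trace}. Let $y$ be a branch of $v$ on a connected open set where $\Delta\Psi=0$, and suppose that $\xi=Ax-y$ takes values in $\cD\cap\{s\ne0\}$. Then $\nabla\xi$ is a multiple of $(\nabla^2U(\xi))^{-1}$. So the map $x\mapsto\nabla U(\xi(x))$ has Jacobian $\lambda(x)I_n$. Comparing mixed derivatives shows that $\lambda$ is constant. Thus
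\begin{equation}\label{eq:equality}
 \nabla U(Ax-y)=\lambda x+c\qquad\text{for some }\lambda\in\R,\ c\in\R^n .
\end{equation}

\subsection{The ellipsoid}
Here $U$ extends continuously to $0$, with $U(0)=-w_\infty/2$, and $U\ge-w(s)/2>U(0)$ on $\{s\ge0\}$. On $\{s>0\}\cup\{0\}$, compose $U$ with a smooth convex nondecreasing function which is constant near $U(0)$ and is the identity above $U(0)+\delta$. For small $\delta$ this gives admissible functions on all of $\R^n$, which converge uniformly to $U$. So $\Psi$ is subharmonic on $\R^n$.

By \eqref{eq:g}, $\vell$ satisfies \ref{it:a} with $\kappa=1/n$. Dilate $v$ so that it has the same coefficient. Then
\[
 v^+-\vell^+=O(|x|^{-n}),\qquad|Ax-\vell^+|\approx|x|^{1-n},\qquad|Ax+\vell^+|\approx|x| .
\]
From the asymptotics of $b_i$, we have $|\nabla U(\xi)|\approx|\xi|^{-1/(n-1)}$ near $0$ and $|\nabla U(\xi)|\approx|\xi|$ near infinity. Hence $|\nabla U|\le C|x|$ on the segments from $Ax\pm v^+$ to $Ax\pm\vell^+$. Since $\Psi$ vanishes for the model, we get $\Psi=O(|x|^{1-n})$. Testing against $\zeta_0(x/R)$ shows that the nonnegative measure $\Delta\Psi$ has mass $O(R^{-1})$ on $B_R$. So $\Psi$ is harmonic, and $\Psi\equiv0$.

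Apply \eqref{eq:equality} to $y=-v^+$ outside a large ball. By \eqref{eq:M}, $\nabla^2U\to(2A)^{-1}$ at infinity. So $\nabla U(Ax+v^+)=x+O(|x|^{-n})$, which forces $\lambda=1$ and $c=0$. By \eqref{eq:graph}, $v=\vell$ near infinity. By Lemma \ref{lem:basic}\ref{it:uc}, $v\equiv\vell$.

\subsection{The paraboloid}
Dilate $v$ so that $b=w_\infty$, and use the notation and normalization of Section \ref{sec:line}. Since $\sigma>0$, the equation $w(s)=-v_t$ defines $s$ on each branch. So $Ax\pm v\in\cD$, and $\Psi$ is subharmonic on $\R^n$. By \eqref{eq:U}, $U=\sum_{i\le r}\xi_i^2/(2g_i)-\varphi$. As $d_i$ and $\varphi$ are odd,
\begin{equation}\label{eq:squares}
 \Psi=\sum_{i\le r}\Big(\frac{(a_ix_i-v_i)^2}{2(a_i-d_i)}+\frac{(a_ix_i+v_i)^2}{2(a_i+d_i)}-a_ix_i^2\Big)
 =\sum_{i\le r}\frac{a_i\,(v_i-d_i(s)x_i)^2}{a_i^2-d_i(s)^2},
\end{equation}
extended continuously to $s=0$. We have $|d_i|<a_i$ for $i<r$, while $a_r<0$ and $|d_r|>|a_r|$. Therefore $\Psi\ge0$.

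Put $p:=r/(r-2)$. Since $\sigma\approx(1+|s|)^{2-r}$, we have $|1/g_i(\pm s)|\le C\sigma^{-p}$. So $\Psi$ has polynomial growth, by \eqref{eq:sigma}. On $\cO$, for the branch $v^+$, we have $s>0$ and $s^{-2}\le C\eps^2$. Hence \eqref{eq:g} gives, with $c_0:=(r-2)^p/r$,
\begin{equation}\label{eq:outer}
 g_i=c_0\sigma^p\big(1+O(\eps^2)\big),\qquad\Psi\approx\sigma^{-p}\sum_{i\le r}(\eta_i-g_ix_i)^2\qquad\text{on }\cO .
\end{equation}
Write $\Psi_R:=\sup_{B_R}\Psi$ and $\cC_\delta(R):=B_R\cap\{\rho\ge\delta R\}$. All statements below concern large $R$.

\begin{Claim}\label{cl:cone}
Let $\phi>0$ satisfy $\phi(2R)\le C\phi(R)$. If $\Psi\le C_\delta\phi(R)$ on $\cC_\delta(R)$ for every $\delta>0$, then $\Psi_R\le C\phi(R)$.
\end{Claim}

\begin{proof}
The mean value inequality gives $\Psi_R\le C\delta^r\Psi_{2R}+C_\delta\phi(2R)$. Take $\delta$ small and iterate over the radii $2^kR$. The remainder tends to $0$ because $\Psi$ has polynomial growth.
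\end{proof}

On $\cC_\delta(R)$, \eqref{eq:sigma} and \eqref{eq:first} give $\sigma\approx I(R)$ and $|\eta|\le C_\delta I(R)$. So $\Psi\le C_\delta(I^{2-p}+I^pR^2)$ there. Since $I^pR^2=I^{2-p}J^{2p-2}$ and $J\le C$, Claim \ref{cl:cone} yields
\begin{equation}\label{eq:crude}
 \Psi_R\le CI(R)^{2-p}.
\end{equation}

We now use bounds for $\Psi$ close to the axis. Take
\[
 \rho=R^{2/3},\qquad|t|\le3R,\qquad\text{so that}\qquad\eps^2\le4R^{-1/3},\qquad\rho/R=R^{-1/3}.
\]
Let $K$ and $k$ be the probability densities on $\R$ proportional to $(\rho^2+a^2)^{-(r+1)/2}$ and $(\rho^2+a^2)^{-(r-1)/2}$. Put
\[
 Y:=K*\mu,\qquad P:=k*d\mu .
\]
Then $\bar\eta=c_1\rho^{-r}Yx'$ and $\bar\sigma=c_2\rho^{2-r}P$. Here and below, the $c_j$ are positive and depend only on $r$. By \eqref{eq:outer},
\[
 |\eta-c_0\sigma^px'|\le C(\Psi_{4R}\,\sigma^p)^{1/2}+C\eps^2\sigma^p\rho .
\]
Take the inner product of $\eta-c_0\sigma^px'$ with $\rho^{r-2}x'$ and average over the sphere. By \eqref{eq:first} and \eqref{eq:second}, $[\sigma^p]=(1+O(\eps^2))\bar\sigma^p$. With $N=N(R)$, we obtain
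\begin{equation}\label{eq:ODE}
 |Y-c_3P^p|\le CR^{-1/3}(N+P^p)+C\rho^{r/2-1}\big(\Psi_{4R}\,P^p\big)^{1/2}\qquad\text{on }[-3R,3R].
\end{equation}
This is an approximate form of the equation $\mu=c_3(\mu')^p$.

\begin{Claim}\label{cl:size}
We have $m(R)\approx N(R)\approx R^{r/2}$ and $\Psi_R\le CR^{2-r/2}$.
\end{Claim}

\begin{proof}
We have $\int_{-3R}^{3R}P\le m(6R)+CR\rho^{r-2}I\le CN$. So there are points $t_\pm\in\pm[2R,3R]$ with $P(t_\pm)\le CN/R$. Note that $(N/R)^p=I^pR^r=NJ^{p-1}$. By \eqref{eq:crude}, the last term of \eqref{eq:ODE} at $t_\pm$ is at most $C(\rho/R)^{r/2-1}N$. Hence
\[
 |Y(t_\pm)|\le CNJ^{p-1}+o(N).
\]
The range $|a|>R$ contributes $O((\rho/R)^rN)$ to $\int K(a)\big(\mu(t_\pm-a)-\mu(\pm R)\big)da$. As $\mu$ is monotone, $Y(t_+)\ge\mu(R)-o(N)$ and $Y(t_-)\le\mu(-R)+o(N)$. Therefore $m/N\le CJ^{p-1}+o(1)$.

By \eqref{eq:J}, $J$ is increasing whenever $R$ is large and $J$ is below a fixed positive constant. So $J\approx1$, which means $N\approx R^{r/2}$. The bound for $\Psi_R$ follows from \eqref{eq:crude}. Finally,
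\[
 cR^{1-r/2}\le I(R)\le m(LR)R^{1-r}+C(LR)^{1-r/2}\qquad\text{for all }L\geq1,
\]
and a large fixed $L$ gives the lower bound for $m$.
\end{proof}

\begin{Claim}\label{cl:improve}
Suppose $\Psi_R\le CR^{2-r/2-2\theta}$ with $\theta\geq0$. Then the same bound holds with $\theta$ replaced by $\theta':=\min\{\theta+\frac16,\frac3{10}\}$.
\end{Claim}

\begin{proof}
Since $\sigma\le C\eps^{r-2}$, we have $P\le CR^{r/2-1}$ on $[-3R,3R]$. So the right side of \eqref{eq:ODE} is at most
\[
 CR^{r/2-1/3}+C\rho^{r/2-1}R^{1-\theta}\le CR^{r/2-\theta'}.
\]
By \eqref{eq:Lip}, $|Y-\mu|\le C\rho R^{r/2-1}$. Thus
\begin{equation}\label{eq:mu}
 \mu=c_3P^p+O(R^{r/2-\theta'})\qquad\text{on }[-3R,3R].
\end{equation}
In particular $-CR^{r/2-\theta'}\le\mu(-R)\le\mu_0$. So $\mu(R)\approx R^{r/2}$ by Claim \ref{cl:size}.

For $t\in[R,2R]$, put
\[
 F(t):=\mu(R)+\int_R^tP=\mu(R)+\int k(a)\big(\mu(t-a)-\mu(R-a)\big)\,da .
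\]
The range $|a|>3R$ has $k$-measure $O((\rho/R)^{r-2})$, and contributes at most $CR\rho^{r-2}I\le C\rho R^{r/2-1}$ to the integral. On $|a|\le3R$ we use \eqref{eq:Lip}. This gives
\[
 F(t)-\mu(t)=O(\rho R^{r/2-1}\log R)=O(R^{r/2-\theta'}).
\]
By \eqref{eq:mu}, $c_3(F')^p=F(1+O(R^{-\theta'}))$. Since $1/p=1-2/r$, this reads $(F^{2/r})'=c_4+O(R^{-\theta'})$. Hence
\[
 \mu(t)^{2/r}-\mu(R)^{2/r}=c_4(t-R)+O(R^{1-\theta'})\qquad\text{for }t\in[R,2R].
\]
Summing over dyadic intervals, and recalling the bound for $\mu(-R)$, we find
\[
 \mu(t)=(c_4t_+)^{r/2}+O(\langle t\rangle^{r/2-\theta'})\qquad\text{on }\R,
\]
where now $t_+=\max\{t,0\}$.

Let $(-\eta_*,\sigma_*)$ be the field \eqref{eq:V} of the density $(c_4t_+)^{r/2}$. It depends only on $r$, and is homogeneous of degree $1-r/2$. Since $\eps\le C_\delta R^{-1/2}$ on $\cC_\delta(R)$, \eqref{eq:first} gives
\begin{equation}\label{eq:limit}
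 |\eta-\eta_*|+|\sigma-\sigma_*|\le C_\delta R^{1-r/2-\theta'}\qquad\text{on }\cC_\delta(R).
\end{equation}
All of this applies in particular to $\vpar$, for which $\eta_i=g_ix_i$. Letting $R\to+\infty$ in that case, and using \eqref{eq:outer} and homogeneity, we see that $\eta_*=c_0\sigma_*^px'$.

Returning to $v$, \eqref{eq:limit} and \eqref{eq:outer} now give $|\eta_i-g_ix_i|\le C_\delta R^{1-r/2-\theta'}$ on $\cC_\delta(R)$. Since $\sigma^{-p}\le CR^{r/2}$, we get $\Psi\le C_\delta R^{2-r/2-2\theta'}$ there. Claim \ref{cl:cone} completes the proof.
\end{proof}

Starting from Claim \ref{cl:size} and applying Claim \ref{cl:improve} twice, we obtain
\[
 0\le\Psi_R\le CR^{2-r/2-3/5}\le CR^{-1/10}.
\]
So $\Psi\equiv0$. Apply \eqref{eq:equality} to $y=v^+$ on $\cO$. By \eqref{eq:squares}, $\partial_iU(Ax-v^+)=\eta_i/g_i=x_i$ for $i\le r$. Thus $\lambda=1$ and $c\in\ker A$. By \eqref{eq:graph}, $v=\vpar(\cdot+c)$ on $\cO$, and hence on $\R^n$ by Lemma \ref{lem:basic}\ref{it:uc}. This proves Theorem \ref{thm:main}. \qed

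\section{Proof of Theorem \ref{thm:spinor}}

We reduce to $1$-forms by a quadratic version of Nance's calibrations \cite{Nance87}. The reduction is modeled on Lee's argument for minimal cycles \cite{Lee26}.

The exterior of a large ball is simply connected, so there $f$ has a harmonic branch
\[
 f^+=Lx+c+\psi,\qquad|\psi|+|x||\nabla\psi|=O(|x|^{2-n}),\qquad\sum_i\gamma_iLe_i=0 .
\]
Choose orthonormal bases of $\R^n$ and $\R^m$ in which $L$ is diagonal, with nonzero entries $a_1,\dots,a_r>0$. The vectors $\gamma_iLe_i$ have lengths $a_i$. So there exist unit vectors $u_1,\dots,u_r$, in some Euclidean space, with $\sum_ia_iu_i=0$. In particular $r\ne1$, and no $a_i$ exceeds the sum of the others.

The branch $f^+$ is not affine. Otherwise it either vanishes identically or has a zero set of codimension at least two. Then $f$ is affine by Lemma \ref{lem:basic}\ref{it:cacc} or \ref{it:uc}, and has no singular points.

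For any such vectors $u_i$, define a quadratic form on $m\times n$ matrices by
\begin{align*}
 E(X)&:=\Big|\sum_{i\le r}X_{ii}u_i\Big|^2+\sum_{i<j\le r}|X_{ij}u_j-X_{ji}u_i|^2+\sum_{\max\{i,j\}>r}X_{ij}^2\\
 &\phantom{:}=|X|^2+2\sum_{i<j\le r}\langle u_i,u_j\rangle(X_{ii}X_{jj}-X_{ij}X_{ji}).
\end{align*}

\begin{Claim}
$E(\nabla f)\equiv0$.
\end{Claim}

\begin{proof}
Let $\Phi(X):=E(X)-|\sum_i\gamma_iXe_i|^2$. As $\gamma_i^T\gamma_j$ is skew for $i\ne j$, $\Phi$ is a linear combination of $2\times2$ minors. So $E(\nabla f)=\Phi(\nabla f)$ is the divergence of an expression bilinear in $f$ and $\nabla f$.

Extend $\psi$ smoothly to $\R^n$. By Lemma \ref{lem:basic}\ref{it:div}, for large $R$ we have $\int_{B_R}\Phi(\nabla f)=\int_{B_R}\Phi(L+\nabla\psi)$, since both equal the same boundary integral. The two quadratic forms defining $\Phi$ are nonnegative and vanish at $L$, so $\Phi(L+X)=\Phi(X)$. Therefore
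\[
 \int_{B_R}E(\nabla f)=\int_{B_R}\Phi(\nabla\psi)\le C\int_{\partial B_R}|\psi||\nabla\psi|=O(R^{2-n}). \qedhere
\]
\end{proof}

If $r<n$, the Claim gives $\partial_n\psi=0$. Then $\psi=0$ and $f^+$ is affine, which we have excluded. Hence $r=n$. By the Claim and Lemma \ref{lem:basic}\ref{it:line}, the part of $f$ orthogonal to the image of $L$ has constant length. Since $f$ has a zero, this part vanishes.

Suppose that each $a_i$ is strictly less than the sum of the others. Given $i\ne j$, the strict inequalities let us choose the unit vectors $u_l$, $l\ne i,j$, so that
\[
 |a_i-a_j|<\Big|\sum_{l\ne i,j}a_lu_l\Big|<a_i+a_j .
\]
We can then close up the polygon with $u_i,u_j$ linearly independent. The Claim gives $\partial_jf_i=0$. So each $f_i^+$ is locally a harmonic function of $x_i$ alone, and $f^+$ is affine, a contradiction.

After relabeling, we thus have $a_n=\sum_{i<n}a_i$. Take $u_1=\dots=u_{n-1}=1$ and $u_n=-1$ in $\R$. The Claim now says that the matrix $(u_i\partial_jf_i)$ is symmetric and trace-free. So $v:=(f_1,\dots,f_{n-1},-f_n)$ is a non-affine $\Z/2$-harmonic $1$-form. It satisfies \eqref{eq:blowdown} with the invertible matrix $\diag(a_1,\dots,a_{n-1},-a_n)$. By Theorem \ref{thm:main}, it is $\vell$ up to a rigid motion and a dilation. \qed

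\end{document}
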